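\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pd}{\partial}
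\newcommand{\id}{\mathrm{id}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\loc}{_{\mathrm{loc}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Whole zero sets of solutions to an elliptic PDE]{Hypersurfaces that are the whole zero set of a solution to a second-order elliptic PDE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the regular level sets of harmonic functions in $\RR^n$, $n\geq3$, up to a diffeomorphism of $\RR^n$: they are exactly the properly embedded hypersurfaces without compact components. Any such hypersurface becomes the whole zero set of a harmonic function after a deformation that is arbitrarily small in the fine $C^0$ topology. The same holds for every analytic second-order elliptic equation that has a positive solution. This improves a theorem of Enciso and Peralta-Salas, which requires cylindrical or periodic geometry at infinity and leaves the other components of the level set uncontrolled. If additional components are allowed, the deformation can be taken small in any fine $C^p$ topology; if they are not, it cannot in general be $C^1$-small. The proof rests on a balayage procedure that preserves the topology of the zero set.
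\end{abstract}
\maketitle

\section{Introduction}

The exact shape of a level set of a harmonic function is subject to strong restrictions~\cite{FNS66}, and it is natural to ask which of them survive when the set may be deformed. A problem of Rubel~\cite[Problem 3.20]{CCH80} asks for a description of the harmonic functions in $\RR^n$ up to homeomorphism, and its most basic instance is to decide which hypersurfaces can occur as a single level set. In the plane one can resort to complex analysis; the zero sets of harmonic polynomials, for example, are classified in~\cite{EJN07}.

In dimension $n\geq3$, the main result is due to Enciso and Peralta-Salas~\cite[Theorem 1.1]{EP13}. They consider \emph{tentacled} hypersurfaces, which have finitely many components, each of them either cylindrical outside a compact set or periodic with controlled ends. They prove that a $C^1$-small diffeomorphism takes any such hypersurface onto a union of components of a level set of a solution to $(\De-k^2)u=0$ in~$\RR^n$. Their estimates use the geometry at infinity. Moreover, the solution comes from a Runge-type theorem, which gives no information on the rest of the level set. Two questions therefore remain:

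\begin{question}\label{Q.1}
Can one realize hypersurfaces with arbitrary ends, such as any open orientable surface in $\RR^3$, or an exotic $\RR^4$ in $\RR^5$?
\end{question}

\begin{question}\label{Q.2}
Can one prescribe the whole level set? For instance, is there a harmonic function in $\RR^3$ that vanishes on a knotted cylinder and nowhere else?
\end{question}

The other results we know of do not answer these questions. Lewy~\cite{Le77} constructed spherical harmonics with only two nodal domains, and the nodal configurations of spherical harmonics on the $2$-sphere are studied in~\cite{EJN07}. The whole nodal set of an eigenfunction on a closed manifold can be prescribed if one is free to choose the metric~\cite{EP15,EPS17}. Recently, Koirala~\cite{Ko26} found harmonic functions in a ball with bounded frequency whose nodal sets have arbitrarily large Betti numbers.

Our main theorem answers both questions in the affirmative. By a \emph{hypersurface} we mean a nonempty, smooth, properly embedded submanifold of codimension~$1$ without boundary, possibly with infinitely many components. We consider operators
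\begin{equation}\label{P}
P=\sum_{i,j=1}^n a^{ij}(x)\,\pd_i\pd_j+\sum_{i=1}^n b^i(x)\,\pd_i+q(x)
\end{equation}
whose coefficients are real-valued and analytic in $\RR^n$, with $(a^{ij})$ symmetric and positive definite at each point. No condition is imposed at infinity.

\begin{theorem}\label{T.1}
Let $n\geq3$ and let $L\subset\RR^n$ be a hypersurface without compact components. Suppose that the equation $Pv=0$ has a positive solution in $\RR^n$, as is the case for $P=\De-k^2$ with $k$ real. Then, for any positive continuous function $\ep(x)$, there are a solution of $Pu=0$ in $\RR^n$ and a smooth diffeomorphism $\Phi$ of $\RR^n$ such that
\[
u^{-1}(0)=\Phi(L)\,,\qquad \nabla u\neq0\ \text{ on }u^{-1}(0)\,,\qquad |\Phi(x)-x|<\ep(x)\ \text{ in }\RR^n\,.
\]
\end{theorem}

A compact component of a level set encloses a bounded domain, so the maximum principle forbids such components in a regular level set of a harmonic function. We thus obtain a complete characterization:

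\begin{corollary}\label{C.1}
Let $n\geq3$. A hypersurface of $\RR^n$ can be mapped onto a regular level set of a harmonic function in $\RR^n$ by a diffeomorphism of $\RR^n$ if and only if it has no compact components.
\end{corollary}

Neither the restriction $n\geq3$ nor the positivity assumption can be omitted from Theorem~\ref{T.1} (Remark~\ref{R.sharp}). The $C^0$ bound cannot be upgraded to a $C^1$ bound either, unless $L$ is already analytic (Appendix~\ref{S.appendix}). This last obstruction disappears if, as in~\cite{EP13}, one allows the level set to have other components. Our second result, whose proof is much simpler, contains \cite[Theorem 1.1]{EP13} as a special case:

\begin{theorem}\label{T.2}
Let $L\subset\RR^n$ be a hypersurface without compact components and let $P$ be any operator of the form~\eqref{P}. Given $c\in\RR$, an integer $p\geq1$ and a positive continuous function $\ep(x)$, there are a solution of $Pu=0$ in $\RR^n$ and a smooth diffeomorphism $\Phi$ of $\RR^n$ with
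\[
\max_{|\al|\leq p}\big|D^\al(\Phi-\id)(x)\big|<\ep(x)
\]
such that $\Phi(L)$ is a union of connected components of $u^{-1}(c)$ on which $\nabla u\neq0$.
\end{theorem}

Both theorems concern one level set. Rubel's problem, which involves all the level sets at once, is not settled here.

The strategy of the proof is described in Section~\ref{S.guide}. Sections~\ref{S.stab} and~\ref{S.local} provide its two ingredients, a stability theorem for certain large perturbations and a family of local solutions to which that theorem applies. Theorems~\ref{T.1} and~\ref{T.2} are proved in Sections~\ref{S.whole} and~\ref{S.union}, respectively.

\section{Strategy of proof and guide to the paper}\label{S.guide}

Let us explain informally how Theorem~\ref{T.1} is proved when $P=\De$ and $n=3$. We start from a smooth function $f$ that vanishes exactly on $L$ and equals $\pm1$ outside a thin neighborhood of~$L$. The error $\De f$ is supported near $L$. Since every component of $L$ is noncompact, one can try to sweep the error to infinity along the surface, as in the classical balayage of poles. The difficulty is that balayage produces enormous oscillations along its path, and these create new zeros.

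Our remedy is to prescribe the oscillations. Observe that the zero set of $x_3+\Real E(x_1+\I x_2)$ is a graph for every entire function $E$, however large. We take
\begin{equation}\label{E}
E(\zeta):=\exp\big(N(\e^{\mu\zeta}-1)\big)\,,
\end{equation}
the function behind Mittag-Leffler's construction of entire functions that are bounded outside a half-strip. In the strip $\mu|\Imag\zeta|<\pi/2$, as $N\to\infty$, it becomes huge in a thin region around the positive real axis and tiny outside it. To localize in $x_3$ as well, we replace $x_1+\I x_2$ by a solution $\zeta$ of the complex eikonal equation whose fibers are parabolas. The solutions modeled on $E(\zeta)$ concentrate near a ribbon transverse to $L$, and they can carry any error supported close to the ribbon to its far end. Their only effect on the zero set is to fold it into many thin pleats, reminiscent of the corrugations of convex integration~\cite{Gr86}.

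The argument has three stages:\smallskip

\noindent\emph{Stage 1: Stability.} In Section~\ref{S.stab} we show that a large oscillatory perturbation only changes the zero set by an isotopy, provided that its phase is constant along a family of transverse curves and its modulus peaks where these curves cross the zero set (Theorem~\ref{T.stab}).

\noindent\emph{Stage 2: Local solutions.} In Section~\ref{S.local} we construct exact solutions asymptotic to a multiple of $E(\zeta)$ near a curved ribbon of any length (Theorem~\ref{T.local}).

\noindent\emph{Stage 3: Balayage.} In Section~\ref{S.whole} we concentrate a compact piece of the error on finitely many parallel ribbons and sweep it away (Proposition~\ref{P.balayage}). Iterating this step proves Theorem~\ref{T.1}.\smallskip

The interplay of local solutions, stability and global approximation comes from~\cite{EP13}. The new point is that the stability theorem also applies in the region through which the error is swept.

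\subsection*{Notation}
Gradients, Hessians $\nabla^2$ and their norms in Sections~\ref{S.local} and~\ref{S.whole} refer to the Riemannian metric $(a^{ij})^{-1}$, whose complex bilinear extension is denoted by $\langle\cdot,\cdot\rangle$. Distances and balls are Euclidean. The support of a diffeomorphism is the closure of the set of points it moves. Functions are smooth and real-valued unless otherwise indicated.

\section{A stability theorem for large perturbations}\label{S.stab}

The perturbations we have to deal with are exponentially large, so Thom's isotopy theorem does not apply to them. In this section we prove a substitute. We begin with a version of Moser's homotopy argument~\cite{Mo65}:

\begin{lemma}\label{L.Moser}
Let $X$ be a vector field on an open set $\Om\subset\RR^n$, and let $f\in C^\infty(\RR^n)$ and $v\in C^\infty_0(\Om)$. Set $f_\theta:=f+\theta v$ and suppose that $f_\theta$ and $Xf_\theta$ have no common zeros in $\Om$ for any $\theta\in[0,1]$. Then
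\[
(f+v)\circ\Psi=\La f\,,
\]
where $\Psi$ is a diffeomorphism supported in $\supp v$ that moves points along the orbits of $X$, and $\La$ is a positive smooth function equal to $1$ outside $\supp v$.
\end{lemma}
\begin{proof}
Let $\Psi_\theta$ be the flow of the time-dependent vector field
\[
Z_\theta:=-\frac{v\,Xf_\theta}{f_\theta^2+(Xf_\theta)^2}\,X\,,
\]
which is smooth and supported in $\supp v$. We have
\[
\pd_\theta f_\theta+Z_\theta f_\theta=k_\theta f_\theta\,,\qquad k_\theta:=\frac{v f_\theta}{f_\theta^2+(Xf_\theta)^2}\,.
\]
The claim follows with $\Psi:=\Psi_1$ and $\La:=\exp\int_0^1k_\theta\circ\Psi_\theta\,d\theta$.
\end{proof}

In the next theorem, the key hypothesis is the formula for $X\phi$. It says that $\phi$ decreases along the orbits of $X$ as one moves away from the hypersurface $\{\tau=0\}$.

\begin{theorem}\label{T.stab}
Let $\tau,\phi,\psi$ be functions and $X,X'$ vector fields on an open set $\Om\subset\RR^n$ such that
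\begin{equation}\label{X}
X\tau=1\,,\qquad X\phi=-\ga\tau\,,\qquad X\psi=0\,,\qquad X'\psi=1
\end{equation}
for some positive function $\ga$. Let $\chi\in C^\infty_0(\Om)$ satisfy $X\chi=X'\chi=0$ on $\{\phi>\frac34\}$. Suppose that, as $N\to\infty$:
\begin{enumerate}
\item $f_N\in C^\infty(\RR^n)$ and $f_N=\la\tau+O(1/N)$ in $C^1\loc(\Om)$, with $\la$ a positive function.
\item $W_N=a_N\e^{N(\phi+\I\psi-1)}$, where the smooth complex-valued functions $a_N$ converge in $C^1\loc(\Om)$ to a function without zeros.
\end{enumerate}
Then for large $N$ one has
\[
(f_N+\chi\Real W_N)\circ\Psi=\La f_N\,,
\]
where $\La$ is positive and equal to $1$ outside $\supp\chi$, and $\Psi$ is a diffeomorphism supported in $\supp\chi$ that preserves every function annihilated by both $X$ and $X'$.
\end{theorem}
\begin{proof}
Replacing $\Om$ by a relatively compact neighborhood of $\supp\chi$, we can assume that all the bounds are uniform. Set
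\[
X_N:=X-\frac{\Imag(Xa_N/a_N)}{N+\Imag(X'a_N/a_N)}\,X'=X+O(1/N)\,.
\]
By~\eqref{X}, the function $\beta_N:=X_NW_N/W_N$ is real and $\beta_N=-N\ga\tau+O(1)$. Since $X_N\chi$ vanishes where $\phi>\frac34$, the function $v:=\chi\Real W_N$ satisfies
\[
X_Nv=\beta_Nv+O(\e^{-N/4})\,.
\]
Hence, at any point of $\Om$ where $f_N+\theta v=0$ for some $\theta\in[0,1]$,
\begin{align*}
X_N(f_N+\theta v)&=X_Nf_N-\beta_Nf_N+O(\e^{-N/4})\\
&=\la+N\ga\la\tau^2+O(|\tau|)+O(1/N)\,.
\end{align*}
As $N\ga\la\tau^2-C|\tau|\geq-C'/N$, this is positive for large $N$. It only remains to apply Lemma~\ref{L.Moser} with the vector field $X_N$.
\end{proof}

\section{Local solutions of Mittag-Leffler type}\label{S.local}

In this section we construct the functions $W_N$. We write $x=(x_1,x_2,y)$ with $y=(x_3,\dots,x_n)$, fix $\ell>1$ and set
\begin{align*}
V_d&:=\big\{|y|^2-1\leq x_1\leq\ell+3,\ |x_2|\leq d\big\}\,,\\
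\Si'&:=\big\{|y|^2+1\leq x_1\leq\ell,\ x_2=0\big\}\,.
\end{align*}
The operator $P$ only needs to be defined near the ribbon $\Si:=V_0$, so the results can be used in any analytic chart. We start with the phase:

\begin{lemma}\label{L.phase}
There is a complex-valued analytic function $\zeta=s+\I t$, defined near $\Si$, such that
\[
\langle\nabla\zeta,\nabla\zeta\rangle=0\,,\qquad \zeta|_{x_2=0}=x_1-|y|^2\,,\qquad \pd_2t>0\,.
\]
The differentials of $s,t,x_3,\dots,x_n$ are linearly independent near $\Si$.
\end{lemma}
\begin{proof}
The differential of the initial datum is real and nonzero. By ellipticity, the eikonal equation on $\{x_2=0\}$ is therefore a quadratic equation for $\pd_2\zeta$ with two distinct, complex conjugate roots. We choose the root in the upper half-plane and apply the Cauchy--Kowalewski theorem; the local solutions patch together by uniqueness. The last assertion holds because, on $\Si$, $dt$ is a nonzero multiple of $dx_2$ and $\pd_1s=1$.
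\end{proof}

For any holomorphic function $H$ and any amplitude $A$ we now have
\begin{equation}\label{conj}
P\big(A\,H(\zeta)\big)=H(\zeta)\,PA+H'(\zeta)\,TA\,,\qquad TA:=2\langle\nabla\zeta,\nabla A\rangle+(P\zeta-q\zeta)A\,.
\end{equation}
The next lemma expresses the classical convergence of progressive wave expansions for analytic equations~\cite{Lu60}. We include a proof, using majorants in the manner of~\cite{Wa72}.

\begin{lemma}\label{L.amplitude}
There are $\de\in(0,\frac12]$ and a complex-valued analytic function $A(x,r)$, defined near $\Si\times[0,\de]$, such that
\[
T\pd_rA+PA=0\,,\qquad TA(\cdot,0)=0\,,\qquad A(\cdot,0)=1\ \text{ on }\Si\,.
\]
\end{lemma}
\begin{proof}
On $\Si$, the coefficient of $\pd_2$ in $T$ has imaginary part $2a^{22}\pd_2t\neq0$. We can thus define analytic germs $A_j$ along $\Si$ by
\[
TA_0=0\,,\quad A_0|_{x_2=0}=1\,,\qquad TA_{j+1}=-PA_j\,,\quad A_{j+1}|_{x_2=0}=0\,.
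\]
The series $A:=\sum_jA_jr^j/j!$ solves the problem formally. By compactness, it suffices to show that $|A_j|\leq C^{j+1}j!$ in a fixed complex neighborhood of any given point of $\Si$, which we translate to the origin.

Write the recursion as $\pd_2A_{j+1}=Q_1A_{j+1}+Q_2A_j$, where $Q_i$ has order $i$ and $Q_1$ does not contain $\pd_2$. Let $\ll$ denote majorization of power series and put $\xi:=\Ga x_2+\sum_{i\neq2}x_i$. There are $M>0$ and $r_0\in(0,1]$ such that, for every $\Ga\geq1$, the function $A_0$ and the coefficients of $Q_1,Q_2$ are $\ll M/(2r_0-\xi)$. Let $\tilde Q_i$ be obtained from $Q_i$ by replacing its nonzero coefficients by this majorant, and set
\[
\theta_j:=j!\,(r_0-\xi)^{-j-1}\,.
\]
Then $\theta_j\ll\theta_{j+1}$ and $\xi\theta_j\ll r_0\theta_j$, and the latter gives $(2r_0-\xi)^{-1}\theta_j\ll\theta_j/r_0$. Consequently
\[
\tilde Q_1\theta_{j+1}\ll C_0\theta_{j+2}\,,\qquad \tilde Q_2\theta_j\ll C_0\Ga^2\theta_{j+2}\,,\qquad \pd_2\theta_{j+1}=\Ga\theta_{j+2}\,,
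\]
with $C_0$ independent of $j$ and $\Ga$. For $\Ga:=C_0+1$, the functions $\tilde A_j:=M(C_0\Ga^2)^j\theta_j$ satisfy $A_0\ll\tilde A_0$ and $\tilde Q_1\tilde A_{j+1}+\tilde Q_2\tilde A_j\ll\pd_2\tilde A_{j+1}$. Induction on $j$ and on the power of $x_2$ yields $A_j\ll\tilde A_j$, which proves the bound.
\end{proof}

To pass from approximate to exact solutions we use a Carleman estimate, as in the construction of complex geometrical optics solutions~\cite{KSU07}. We need the following theorem of H\"ormander (\cite[Theorem 8.3.1]{Ho63}; see also~\cite[Section 3]{LL12}). Let $\Om$ be a bounded open set and let $w$ be smooth near $\overline\Om$. Suppose that at each point of $\overline\Om$ one has $\nabla w\neq0$ and
\begin{equation}\label{Horm}
\nabla^2w(\nu,\nu)+\nabla^2w(\nu',\nu')>0
\end{equation}
for $\nu:=\nabla w/|\nabla w|$ and all unit vectors $\nu'\perp\nu$. Then
\[
N^{3/2}\|\e^{Nw}v\|_{L^2}\leq C\|\e^{Nw}P^*v\|_{L^2}
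\]
for all $v\in C^\infty_0(\Om)$ and all large $N$, where $P^*$ is the formal adjoint. By the Hahn--Banach theorem, for large $N$ and any $G\in L^2(\Om)$ one can then find $R$ with
\begin{equation}\label{solve}
PR=G\ \text{ in }\Om\,,\qquad \|\e^{-Nw}R\|_{L^2(\Om)}\leq\|\e^{-Nw}G\|_{L^2(\Om)}\,.
\end{equation}

We can now prove the main result of this section. The reason it works on a ribbon of any length is that translating $\zeta$ by $-\de$ multiplies $\e^{\mu\zeta}$ by a very small factor. This leaves enough room to fit a Carleman weight between the error and the main term.

\begin{theorem}\label{T.local}
For every sufficiently small $d>0$ there is $\mu>0$ with the following properties. Set $\phi+\I\psi:=\e^{\mu\zeta}$ and
\[
\Om:=\big\{x\in\operatorname{int}V_d:\ \mu|t|<\tfrac\pi2,\ \phi>\tfrac14\big\}\,,\qquad \Om':=\big\{x\in\Om:\ \phi>\e^{\mu/2}\big\}\,.
\]
\begin{enumerate}
\item $\Si'\subset\Om'$, and the set $\{x\in\Om:\phi\geq\frac12,\ x_1\leq\ell+\frac52\}$ is compact.
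\item For any $g\in C^\infty_0(\Om')$ and all large $N$, the equation $PW_N=g$ has a smooth solution $W_N=a_N\e^{N(\phi+\I\psi-1)}$ in $\Om$, where $a_N$ converges in $C^1\loc(\Om)$ to a function without zeros.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $d$ so small that the conclusions of Lemmas~\ref{L.phase} and~\ref{L.amplitude} hold near $V_d$, that $A(\cdot,0)$ has no zeros in $V_d$, and that $s<-\frac12$ on the face $x_1=|y|^2-1$. On the faces $|x_2|=d$, the function $|t|$ has a positive lower bound. Since $\phi=\e^{\mu s}\cos\mu t$, for large $\mu$ the closure of $\Om$ only meets $\pd V_d$ on the face $x_1=\ell+3$. Besides, $t=0$ and $\phi\geq\e^\mu$ on $\Si'$. This proves the first assertion.

With $E$ as in~\eqref{E}, consider the approximate solution
\[
W^0_N(x):=\int_0^\de A(x,r)\,E'\big(\zeta(x)-r\big)\,dr\,.
\]
Write $F:=\e^{\mu\zeta}$ and $\ka:=\e^{-\mu\de}$. An integration by parts gives
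\[
\frac{W_N^0}{E(\zeta)}=A(\cdot,0)-A(\cdot,\de)\,\e^{-N(1-\ka)F}+\int_0^\de\pd_rA(\cdot,r)\,\e^{-N(1-\e^{-\mu r})F}\,dr\,.
\]
As $\Real F>\frac14$, the last exponential is bounded in $C^1(\Om)$ uniformly in $N$ and $r$, and tends to zero in this norm for each $r>0$. Therefore
\begin{equation}\label{main}
W_N^0/E(\zeta)\to A(\cdot,0)\quad\text{in }C^1(\Om)\,.
\end{equation}
By~\eqref{conj}, Lemma~\ref{L.amplitude} and another integration by parts,
\[
PW_N^0=\int_0^\de\big(PA\,E'(\zeta-r)+TA\,E''(\zeta-r)\big)\,dr=-TA(\cdot,\de)\,E'(\zeta-\de)\,.
\]
Since $\de\leq\frac12$, we have $\ka\phi\geq1$ on the support of $g$. Hence $G_N:=g-PW_N^0$ satisfies
\begin{equation}\label{error}
|G_N|\leq CN\e^{N(\ka\phi-1)}\quad\text{in }\Om\,,
\end{equation}
with $C$ independent of $N$.

To remove this error, let $s_0:=\max_{V_d}s$ and define the weight
\[
w:=4\ka\,\phi^{1+\al}\,,\qquad \al:=\frac\de{2s_0}\in(0,1)\,.
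\]
On $\overline\Om$ we have $\frac14\leq\phi^\al\leq\e^{\mu\de/2}$, so for large $\mu$
\begin{equation}\label{between}
\ka\phi\leq w\leq\phi/2\,.
\end{equation}
Let us check~\eqref{Horm}. By the eikonal equation, $\nabla\phi$ and $\nabla\psi$ are orthogonal and have the same length $\mu|F||\nabla s|>0$. Thus $dF(\nu)=|\nabla\phi|$ and $dF(\nu')=\I b|\nabla\phi|$ for some $b\in[-1,1]$. From the identity $\nabla^2F=F^{-1}dF\otimes dF+\mu F\nabla^2\zeta$ we get
\[
\nabla^2\phi(\nu,\nu)+\nabla^2\phi(\nu',\nu')\geq(1-b^2)|\nabla\phi|^2\frac{\phi}{|F|^2}-C_1\mu|F|\geq-C_1\mu|F|\,.
\]
Now $\nabla^2w$ is a positive multiple of $\nabla^2\phi+\al\phi^{-1}d\phi\otimes d\phi$, and the second term contributes $\al|\nabla\phi|^2/\phi\geq c_1\mu^2|F|$. The constants $c_1,C_1>0$ do not depend on $\mu$, so~\eqref{Horm} holds for large $\mu$. We fix such a $\mu$.

By~\eqref{solve}, \eqref{error} and~\eqref{between}, there is a solution of $PR_N=G_N$ with $\|\e^{-Nw}R_N\|_{L^2(\Om)}\leq CN\e^{-N}$. It is smooth by ellipticity. Interior estimates on balls of radius $1/N$, where $Nw$ has bounded oscillation, give
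\[
|R_N|+N^{-1}|\nabla R_N|\leq CN^{1+n/2}\,\e^{N(w-1)}
\]
on each compact subset of $\Om$. Since $|E(\zeta)|=\e^{N(\phi-1)}$ and $w\leq\phi-\frac18$, it follows that $R_N/E(\zeta)\to0$ in $C^1\loc(\Om)$. In view of~\eqref{main}, $W_N:=W_N^0+R_N$ is the desired solution.
\end{proof}

\section{Noncompact level sets: the case of the whole zero set}\label{S.whole}

In this section we prove Theorem~\ref{T.1}. A positive solution $v_0$ is analytic, so we can replace $P$ by the operator $v\mapsto v_0^{-1}P(v_0v)$ and assume that
\[
P1=0\,.
\]
We also assume that $\ep\leq1$.

Take a closed tubular neighborhood of $L$, fibered by normal segments, so thin that $|x-x'|<\ep(x)/2$ whenever $x$ and $x'$ lie on the same segment. We identify its interior $U$ with $L\times\RR$, denote its points by $(z,\tau)$, with $L=\{\tau=0\}$, and write $\pi(z,\tau):=z$. Since $\RR^n$ is simply connected, the components of $\RR^n\setminus L$ can be given signs that change across $L$. Orienting $\tau$ accordingly, we get a smooth function $\si:\RR^n\to[-1,1]$ that equals $\pm1$ outside $L\times(-1,1)$ and, in $U$, is a nondecreasing function of $\tau$ equal to $\tau$ for small $|\tau|$.

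The intermediate objects of the construction have the right zero set, but only satisfy the equation away from a part of $U$:

\begin{definition}
Let $f\in C^\infty(\RR^n)$ and let $\Phi$ be a diffeomorphism of $\RR^n$ with compact support in $U$. The pair $(f,\Phi)$ is \emph{admissible} if $\supp Pf\subset L\times[-\tau_0,\tau_0]$ for some $\tau_0$ and
\[
f\circ\Phi=\la\si
\]
for a smooth function $\la$ with $\inf\la>0$. Its \emph{defect} is the closed subset $\pi(\Phi^{-1}(\supp Pf))$ of~$L$.
\end{definition}

The pair $(\si,\id)$ is admissible, and our task is to move the defect to infinity. We first show that small errors can be corrected, at the expense of a defect located as far away as we wish.

\begin{lemma}\label{L.correct}
Let $S\subset U$ be compact and let $O\subset L$ be an open set with compact complement. There are a closed set $O'\subset L$ contained in $O$ and a compact set $K$, with $S\subset K\subset U$, for which the following holds. For any smooth $e$ supported in $S$ with $|e|\leq\de$ there is $h\in C^\infty(\RR^n)$ such that $Ph-e$ is supported in $O'\times[-1,1]$ and
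\begin{equation}\label{small}
|h|\leq C\de|\si|\ \text{ outside }K\,,\qquad \|h\|_{C^1(Q)}\leq C_Q\de\,,\qquad \|h\|_{C^p(Q')}\leq C_{Q',p}\,\de\,.
\end{equation}
Here $p$ is arbitrary, $Q$ and $Q'$ are any compact sets with $Q'\cap S=\emptyset$, and the constants do not depend on $e$ or $\de$.
\end{lemma}
\begin{proof}
As $L$ is noncompact, we can take a closed ball $B_0\subset(O\setminus\pi(S))\times(-1,1)$. Let $x_0$ be its center and let $B(x_0,R_0)$ be an open ball containing $S\cup B_0$. For suitably large $\al$ and $C$, the function $w:=C(1-\e^{-\al|x-x_0|^2})$ satisfies $Pw\leq-1$ in $B(x_0,R_0+1)\setminus B_0$. Let $\bar w$ be the minimum of $w$ and its constant value on $\pd B(x_0,R_0)$. Since $P1=0$, this is a bounded supersolution in $\RR^n\setminus B_0$.

For $R>R_0$, solve $Ph_R=e$ in $B(x_0,R)\setminus B_0$ with zero boundary values. The maximum principle gives $|h_R|\leq\de\bar w$. Letting $R\to\infty$ along a subsequence, we obtain a solution of $P\tilde h=e$ in $\RR^n\setminus B_0$ with $|\tilde h|\leq C\de$.

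Now fix a smooth function $\chi$ that vanishes near $B_0$, equals $\si^2$ outside a compact set $K$ with $S\subset K\subset U$, and satisfies $\supp(1-\chi)\subset(O\setminus\pi(S))\times[-1,1]$. This is possible because $O\setminus\pi(S)$ has compact complement in $L$. Set $h:=\chi\tilde h$ and $O':=\pi(\supp(1-\chi))$. The bounds on the derivatives follow from interior elliptic estimates.
\end{proof}

Corrections of this kind only move the zero set slightly along the fibers:

\begin{lemma}\label{L.graph}
Let $f=\la\si$ with $\inf\la>0$, and let $h$ satisfy~\eqref{small} with fixed constants. For small $\de$, the zero set of $f+h$ is a graph $\tau=\eta(z)$ on which $\pd_\tau(f+h)>0$, where $\supp\eta\subset\pi(K)$ and $\|\eta\|_{C^1}=O(\de)$. There is a diffeomorphism $\Theta$ supported in $\pi(K)\times[-1,1]$ such that
\[
\pi\circ\Theta=\pi\,,\qquad (f+h)\circ\Theta=\la'\si\,,\qquad\inf\la'>0\,.
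\]
As $\de\to0$, we have $\Theta\to\id$ and $\la'\to\la$ in $C^\infty\loc$ outside the closure of $\pi(S)\times\RR$.
\end{lemma}
\begin{proof}
Outside $K$, the quotient $(f+h)/\si$ is smooth and at least $\frac12\inf\la$ for small $\de$. For some $\tau_1>0$ we have $\pd_\tau f>0$ on $\pi(K)\times[-\tau_1,\tau_1]$, while $|f|$ has a positive lower bound on $\{|\tau|\geq\tau_1\}$. Hence $f+h$ has exactly one zero on each fiber, which is simple, and no other zeros. By the implicit function theorem, $\eta=O(\de)$ in $C^1(L)$ and in $C^\infty\loc(L\setminus\pi(S))$. It suffices to take $\Theta(z,\tau):=(z,\tau+\chi(\tau)\eta(z))$, with $\chi\in C^\infty_0((-1,1))$ a fixed function equal to $1$ near $0$.
\end{proof}

We come to the central step. A \emph{channel into} an open set $O\subset L$ is an open set $D\subset L$, together with a diffeomorphism $(z_1,\dots,z_{n-1}):D\to\RR^{n-1}$, such that $\{z_1\geq\ell\}\subset O$ for large $\ell$. The following proposition sweeps the defect along a channel.

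\begin{proposition}\label{P.balayage}
Let $O\subset L$ be an open set with compact complement, let $D$ be a channel into $O$, and let $(f,\Phi)$ be an admissible pair with defect $\cD\subset O\cup D$. Then there is a sequence of admissible pairs $(f_m,\Phi_m)$ with defect contained in $O$ such that:
\begin{enumerate}
\item The supports of $\Phi_m$ lie in a fixed compact subset of $U$, and $\pi\circ\Phi_m^{-1}\to\pi\circ\Phi^{-1}$ uniformly in $U$.
\item Writing $f_m\circ\Phi_m=\la_m\si$, we have $\Phi_m\to\Phi$ and $\la_m\to\la$ in $C^\infty\loc$ outside the closure of $D\times\RR$.
\end{enumerate}
\end{proposition}
\begin{proof}
Neither this proof nor the two preceding lemmas use that the fibers of $\pi$ are straight. We can therefore transport $L$, $\si$ and the product structure of $U$ by $\Phi$, and assume that $\Phi=\id$.

Let $g:=\chi_0(z)\,Pf\in C^\infty_0(D\times\RR)$, where $\chi_0\in C^\infty_0(D)$ equals $1$ near the compact set $\cD\setminus O$. After translating the coordinate $z_1$, we can choose $\ell>1$ such that $\{z_1\geq\ell\}\subset O$ and
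\begin{equation}\label{suppg}
z_3^2+\cdots+z_{n-1}^2+\tau^2+1<z_1<\ell\,,\qquad |z_2|<\ell\qquad\text{on }\supp g\,.
\end{equation}
Here we use that $n\geq3$, so that there is a coordinate $z_2$; for $n=3$, the variables with indices $3,\dots,n-1$ are absent. Let $S\subset D\times\RR$ be the cube where all the $|z_j|$ and $|\tau|$ are at most $\ell+5$, and let $O'$ and $K$ be given by Lemma~\ref{L.correct}. The set
\[
O'':=O'\cup\pi\big(\supp(Pf-g)\big)\cup\pi\big(S\cap\{z_1\geq\ell\}\big)
\]
is closed in $L$ and contained in $O$. We write $\equiv$ for equality modulo functions supported in $O''\times[-\tau_0,\tau_0]$ for some $\tau_0$. Thus $Pf\equiv g$.

In what follows $m$ is a large integer, and the constants in $O(1/m)$ only depend on the objects chosen so far.\smallskip

\noindent\emph{Step 1: The ribbons.} By Weierstrass' theorem, there are analytic functions that differ from $z_1,\dots,z_{n-1},\tau$ by less than $1/m$ in $C^3(S)$. Until the end of the proof we denote them by $x_1,\dots,x_n$. They form a chart in the interior of $S$ whose range contains $[-\ell-4,\ell+4]^n$.

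For each integer $i$ with $|i|\leq(\ell+1)m$, we apply Lemma~\ref{L.phase} in the coordinates $(x_1,x_2-i/m,y)$. Let $Y$ be the vector field with $Yx_n=1$ that annihilates $s,t,x_3,\dots,x_{n-1}$. On the ribbon, $Y=\pd_n+2x_n\pd_1$. We then apply Theorem~\ref{T.local} with $d<1/(2m)$ so small that, in $V_d$,
\begin{equation}\label{thin}
\big|s-x_1+|y|^2\big|<1/m\,,\qquad |Y-\pd_n-2x_n\pd_1|<1\,.
\end{equation}
This yields finitely many pairwise disjoint open sets $\Om_i\subset S$, with subsets $\Om_i'$. We omit the index $i$ from $s,t,\mu,\phi,\psi$.\smallskip

\noindent\emph{Step 2: Concentrating the error.} By~\eqref{suppg} and the first part of Theorem~\ref{T.local}, $\supp g\cap\{x_2=i/m\}$ is contained in $\Om_i'$. We can thus take a nonnegative $\om\in C^\infty_0(\RR)$ of integral $1/m$, supported so close to $0$ that
\[
g_i:=\om(x_2-i/m)\,g
\]
belongs to $C^\infty_0(\Om'_i)$ for $|i|\leq(\ell+1)m$ and vanishes for the other $i$. Let $\vartheta$ be the function of period $1/m$ and zero mean with $\vartheta''=\sum_{i\in\ZZ}\om(\cdot-i/m)-1$. The integral of $|\vartheta''|$ over a period is at most $2/m$, so $|\vartheta|+|\vartheta'|\leq4/m$ however concentrated $\om$ is. Therefore the functions
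\[
h_0:=\frac{\vartheta(x_2)\,g}{|\nabla x_2|^2}\,,\qquad e:=\vartheta''(x_2)\,g-Ph_0
\]
are supported in $S$ and satisfy $\|h_0\|_{C^1}+\|e\|_{C^0}=O(1/m)$. Lemma~\ref{L.correct} provides $h_1$ with $Ph_1\equiv e$, and then $\tilde f:=f+h_0+h_1$ satisfies
\begin{equation}\label{layers}
P\tilde f\equiv g+\vartheta''(x_2)\,g=\sum_ig_i\,.
\end{equation}
The sum $h_0+h_1$ obeys~\eqref{small} with $\de=O(1/m)$. By Lemma~\ref{L.graph}, in $U$ we can write $\tilde f=\tilde\la\tilde\tau$, with $\tilde\la$ smooth and positive and
\begin{equation}\label{ttau}
\tilde\tau:=\tau-\eta(z)\,,\qquad\|\tilde\tau-x_n\|_{C^1(S)}=O(1/m)\,.
\end{equation}

\noindent\emph{Step 3: Removing the error.} In each $\Om_i$ we set
\[
\rho:=s+x_3^2+\cdots+x_{n-1}^2+\tilde\tau^2\,.
\]
By~\eqref{thin} and~\eqref{ttau},
\begin{equation}\label{rho}
\rho=x_1+O(1/m)=z_1+O(1/m)\,.
\end{equation}
Let $\chi:=\chi_1(\phi)\chi_2(\rho)$, where $\chi_1(\phi)$ is $0$ for $\phi\leq\frac12$ and $1$ for $\phi\geq\frac34$, while $\chi_2(\rho)$ is $1$ for $\rho\leq\ell+1$ and $0$ for $\rho\geq\ell+2$. Then $\chi\in C^\infty_0(\Om_i)$ by the first part of Theorem~\ref{T.local}, and $\chi=1$ on $\supp g_i$.

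Let $W_N$ be the solution of $PW_N=-g_i$ in $\Om_i$ given by Theorem~\ref{T.local}. Define $v_N$ as $\chi\Real W_N$ in each $\Om_i$ and as zero elsewhere. In $\Om_i$,
\[
Pv_N=-g_i+\chi_2(\rho)\,[P,\chi_1(\phi)]\Real W_N+[P,\chi_2(\rho)]\big(\chi_1(\phi)\Real W_N\big)\,.
\]
By~\eqref{rho}, the last term is supported in $S\cap\{z_1\geq\ell\}$. The middle terms define a function $e_N$, supported in fixed compact subsets of the sets $\Om_i$ on which $\phi\leq\frac34$. Hence $\|e_N\|_{C^0}\leq C_mN\e^{-N/4}$, and we take $N\geq m$ so large that this is less than $1/N$. Lemma~\ref{L.correct} gives $h_2$ with $Ph_2\equiv-e_N$ that obeys~\eqref{small} with $\de=1/N$. By~\eqref{layers},
\begin{equation}\label{fm}
f_m:=\tilde f+h_2+v_N\qquad\text{satisfies}\qquad Pf_m\equiv0\,.
\end{equation}

\noindent\emph{Step 4: The zero set.} By~\eqref{thin} and~\eqref{ttau}, $Y\tilde\tau=1+O(1/m)>0$. The differentials of $s,t,x_3,\dots,x_{n-1},\tilde\tau$ are therefore independent in $\Om_i$. Since $d\psi=\mu\psi\,ds+\mu\phi\,dt$ and $\phi>0$, the forms
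\[
d\rho\,,\ d\psi\,,\ dx_3\,,\ \dots\,,\ dx_{n-1}\,,\ d\tilde\tau
\]
are also a coframe. Let $X$ and $X'$ be the elements of the dual frame that correspond to $d\tilde\tau$ and $d\psi$, respectively. From $X\rho=0$ we get $Xs=-2\tilde\tau$. Applying $X$ to the identity $\phi^2+\psi^2=\e^{2\mu s}$ then gives
\[
X\phi=-\frac{2\mu\,\e^{2\mu s}}{\phi}\,\tilde\tau\,.
\]
Thus~\eqref{X} holds with $\tilde\tau$ in place of $\tau$. Moreover, $\chi=\chi_2(\rho)$ on $\{\phi>\frac34\}$, so $X\chi=X'\chi=0$ there. None of these objects depends on $N$.

We can now apply Theorem~\ref{T.stab} in each $\Om_i$ to the functions $\tilde f+h_2=\tilde\la\tilde\tau+O(1/N)$. Fixing $N=N(m)$ large enough, we obtain
\[
f_m\circ\Psi=\La\,(\tilde f+h_2)\,,
\]
where $\La$ is positive and equal to $1$ outside $S$, and $\Psi$ is a diffeomorphism supported in $\bigcup_i\Om_i$. This diffeomorphism preserves each $\Om_i$ and the functions $\rho,x_3,\dots,x_{n-1}$ on it. By~\eqref{rho}, and because $x_2$ varies by less than $1/m$ in $\Om_i$, it changes each coordinate $z_j$ by $O(1/m)$.

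Finally, let $\Theta$ be the diffeomorphism that Lemma~\ref{L.graph} associates with $h_0+h_1+h_2$, and set $\Phi_m:=\Psi\circ\Theta$. Then $f_m\circ\Phi_m=(\La\circ\Theta)\la'\si$, so the pair $(f_m,\Phi_m)$ is admissible. The first property in the statement holds because $\pi\circ\Phi_m^{-1}=\pi\circ\Psi^{-1}$. The second follows from Lemma~\ref{L.graph}, as $\Phi_m=\Theta$ and $\la_m=\la'$ outside $\pi(S)\times\RR$. By~\eqref{fm}, the defect lies within a distance $O(1/m)$ of $O''$. Since $O''$ is closed and disjoint from the compact set $L\setminus O$, the defect is contained in $O$ for large~$m$.
\end{proof}

The main theorem follows by iterating this proposition:

\begin{proof}[Proof of Theorem~\ref{T.1}]
Since $L$ has no compact components, it has an exhaustion by compact sets $\emptyset=K_0\subset K_1\subset\cdots$ such that no component of $O_j:=L\setminus K_j$ is relatively compact. The closures $U_j$ of the sets $O_j\times\RR$ eventually leave every compact subset of $\RR^n$. We choose an increasing sequence of compact sets $Q_j\subset\RR^n\setminus U_j$ whose interiors cover $\RR^n$.

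Let $\cN$ be the set of pairs $(z,z')\in L\times L$ such that $|x-x'|<\ep(x)/2$ for all $x$ and $x'$ in the closed normal segments through $z$ and $z'$, respectively. It is an open neighborhood of the diagonal. Starting with $(\si,\id)$, we construct admissible pairs $(f_j,\Phi_j)$, with $f_j\circ\Phi_j=\la_j\si$, such that:
\begin{itemize}
\item[(a)] The defect $\cD_j$ is contained in $O_j$.
\item[(b)] $(\pi(\Phi_j^{-1}(x)),\pi(x))\in\cN$ for all $x\in U$.
\item[(c)] $\|\Phi_{j+1}-\Phi_j\|_{C^j(Q_j)}+\|\la_{j+1}-\la_j\|_{C^j(Q_j)}<2^{-j}$, and on $Q_j$ the quotients $\la_{j+1}/\la_j$ and $\det D\Phi_{j+1}/\det D\Phi_j$ exceed $1-2^{-j-1}$.
\end{itemize}

Suppose that $(f_j,\Phi_j)$ is given. Every point of $\cD_j\cap K_{j+1}$ can be joined to a point of $O_{j+1}$ by an embedded arc in $O_j$, and a thin tubular neighborhood of this arc, slightly prolonged, is a channel into $O_{j+1}$. Finitely many such channels $D_1,\dots,D_r\subset O_j$ cover the compact set $\cD_j\cap K_{j+1}$. We apply Proposition~\ref{P.balayage} successively, for $i=1,\dots,r$, with
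\[
D=D_i\,,\qquad O=O_{j+1}\cup D_{i+1}\cup\cdots\cup D_r\,.
\]
The resulting pair has defect in $O_{j+1}$. If $m$ is large enough each time, the first property in the proposition preserves~(b) and the second ensures~(c).

By~(c), $\Phi_j$ converges in $C^\infty\loc(\RR^n)$ to a local diffeomorphism $\Phi$, and $\la_j$ converges to a positive smooth function $\la$. By~(b), $|\Phi_j(x)-x|<\ep(x)/2$, so $|\Phi(x)-x|<\ep(x)\leq1$. In particular $\Phi$ is proper, hence a covering map, and therefore a diffeomorphism of $\RR^n$. It follows that $f_j$ converges in $C^\infty\loc(\RR^n)$ to
\[
u:=(\la\si)\circ\Phi^{-1}\,.
\]
The zero set of $u$ is $\Phi(L)$, and $\nabla u\neq0$ on it. By~(a), $Pf_j$ is supported in $\Phi_j(U_j)$. These sets eventually leave every compact set, so $Pu=0$.
\end{proof}

\begin{example}
By the classification of noncompact surfaces~\cite{Ri63}, every connected open orientable surface embeds properly in $\RR^3$, so it is diffeomorphic to the whole zero set of a harmonic function. The embedding can be knotted in any way. If $M$ is an exotic $\RR^4$, then $M\times\RR$ is diffeomorphic to $\RR^5$~\cite{St62}, so $M$ is diffeomorphic to the zero set of a harmonic function in $\RR^5$. This settles Questions~\ref{Q.1} and~\ref{Q.2}.
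\end{example}

\begin{remark}\label{R.sharp}
Theorem~\ref{T.1} fails for $n=2$. Indeed, if $H$ is entire and the zero set of $\Real H$ is a single regular curve, then $\Imag H$ is strictly monotone along it. Thus $H$ takes each imaginary value at most once, so it is affine by Picard's theorem and the curve is a straight line. The theorem also fails for $P=\De+1$, which has no positive solutions. Every solution then has a zero in every ball of a certain fixed radius, so its zero set cannot stay close to a hyperplane.
\end{remark}

\section{Noncompact level sets: the case of a union of components}\label{S.union}

In this section we prove Theorem~\ref{T.2}. The argument follows the usual scheme of Carleman approximation on nowhere dense sets (cf.~\cite{GG95}), except that the hypersurface is moved slightly at each step. This is what makes estimates at infinity unnecessary.

We use two theorems of Lax and Malgrange (\cite{Ma56}, \cite[Section 3.10]{Na68}). First, $P$ maps $C^\infty(\RR^n)$ onto itself. Second, if the complement of a compact set has no bounded components, then any solution defined near this set can be approximated on it, in any $C^m$ norm, by solutions in $\RR^n$. Let us say that a compact set $K$ is \emph{full} if $\RR^n\setminus(K\cup L)$ has no bounded components. The inductive step is the following:

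\begin{lemma}\label{L.step}
Let $K\subset K'$ be compact sets, with $K$ full, and let $m\geq1$. Suppose that $f\in C^\infty(\RR^n)$ satisfies $f=c$ and $\nabla f\neq0$ on $L$, and $Pf=0$ near $K$. Then there are $f'\in C^\infty(\RR^n)$ and a diffeomorphism $\Psi$ such that $f'=c$ and $\nabla f'\neq0$ on $\Psi(L)$, and $Pf'=0$ near $\Psi(K')$. The norms $\|f'-f\|_{C^m(\Psi(K))}$ and $\|\Psi-\id\|_{C^m(\RR^n)}$ can be made arbitrarily small, with $\Psi$ supported in a fixed compact set.
\end{lemma}
\begin{proof}
Since $L$ is noncharacteristic, we can solve recursively for the normal Taylor coefficients of a function $f_0$ that vanishes on $L$ together with its gradient and makes $P(f+f_0)$ vanish to infinite order on $L$. These coefficients are zero near $K\cap L$, so Borel's lemma yields such an $f_0$ that vanishes near $K$. Hence we may assume that $Pf$ vanishes to infinite order on $L$.

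Take an open ball $B\supset K'$ and $\chi\in C^\infty_0(\RR^n)$ equal to $1$ near $\overline B$. Let $\chi_\de$ be equal to $1$ where $\dist(\cdot,L)\leq\de$ and to $0$ where $\dist(\cdot,L)\geq3\de$, with $D^\al\chi_\de=O(\de^{-|\al|})$. Then $\chi\chi_\de Pf$ is $O(\de^2)$ in every $C^r$ norm. By the surjectivity of $P$ and the open mapping theorem, there is a solution of $Ph=\chi\chi_\de Pf$ with $\|\chi h\|_{C^{m}}=O(\de^2)$.

Set $f_1:=f-\chi h$. The implicit function theorem gives a diffeomorphism $\Theta$, supported in a fixed compact set, such that $\|\Theta-\id\|_{C^m}=O(\de^2)$ and $f_1=c$, $\nabla f_1\neq0$ on $\Theta(L)$. In a fixed neighborhood of $\overline B$ we have $Pf_1=(1-\chi_\de)Pf$. So, for small $\de$, $Pf_1=0$ near the compact set
\[
S:=\Theta\big(K\cup(L\cap\overline B)\big)\,.
\]

The complement of $S$ has no bounded components, because $K$ is full and $L$ is nowhere dense. Thus $S$ has a compact neighborhood $S'$ with the same property near which $Pf_1=0$. Let $v$ be a solution in $\RR^n$ close to $f_1$ in $C^m(S')$. Put $f':=f_1+\chi'(v-f_1)$, where $\chi'\in C^\infty_0(\Theta(B))$ equals $1$ near $\Theta(K')$. Then $f'-f_1$ is $C^m$-small on $S'\cup(\RR^n\setminus\supp\chi')$, which is a neighborhood of $\Theta(K\cup L)$ independent of $v$. A second application of the implicit function theorem gives a $C^m$-small diffeomorphism $\Theta'$ such that $f'=c$ and $\nabla f'\neq0$ on $\Theta'(\Theta(L))$. If $v$ is close enough to $f_1$, the map $\Psi:=\Theta'\circ\Theta$ has the required properties.
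\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.2}]
The boundary of a bounded component of $\RR^n\setminus L$ would be a compact union of components of $L$, so the empty set is full. If $B$ is a closed ball whose boundary is transverse to $L$, the same argument shows that the closure of every bounded component of $\RR^n\setminus(B\cup L)$ meets $\pd B$. By transversality there are finitely many such components, and adding their closures to $B$ produces a full set. Hence $\RR^n$ has an exhaustion by full sets $K_j$, with $K_0=\emptyset$ and $K_j\subset\operatorname{int}K_{j+1}$.

Start with $\Phi_0:=\id$ and any smooth $f_0$ having $L$ as its regular level set $f_0^{-1}(c)$. Given $f_j$ and $\Phi_j$, apply Lemma~\ref{L.step} to $f_j$, the hypersurface $\Phi_j(L)$ and the sets $\Phi_j(K_j)\subset\Phi_j(K_{j+1})$, with $m=p+j$. Set $f_{j+1}:=f'$ and $\Phi_{j+1}:=\Psi\circ\Phi_j$. We can arrange that
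\begin{gather*}
\max_{|\al|\leq p+j}\big|D^\al(\Phi_{j+1}-\Phi_j)(x)\big|<2^{-j-2}\ep(x)\,,\qquad \|f_{j+1}-f_j\|_{C^{p+j}(\Phi_{j+1}(K_j))}<2^{-j}\,,\\
|\nabla f_{j+1}|\circ\Phi_{j+1}\geq(1-2^{-j-1})\,|\nabla f_j|\circ\Phi_j\quad\text{on }L\cap K_{j-1}\quad(j\geq1)\,.
\end{gather*}
We may assume that $\ep<1/(2n)$. Then $\Phi_j$ converges in $C^\infty\loc$ to a diffeomorphism $\Phi$ satisfying the stated bound, and $f_j$ converges to a solution of $Pu=0$ in $\RR^n$ with $u=c$ and $\nabla u\neq0$ on $\Phi(L)$. By the implicit function theorem, the closed set $\Phi(L)$ is open in $u^{-1}(c)$, so it is a union of components.
\end{proof}

\appendix

\section{The case of a $C^1$-small diffeomorphism}\label{S.appendix}

Here we show that the conclusions of Theorems~\ref{T.1} and~\ref{T.2} cannot be achieved at the same time when $L$ is not analytic. The proof is a compactness argument in the spirit of the Harnack inequality for harmonic functions with a common zero set~\cite{LM15}.

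\begin{proposition}
Let $L$ be a hypersurface and let $\Phi_m$ be diffeomorphisms of $\RR^n$ that converge to the identity in $C^1\loc$. If each $\Phi_m(L)$ is the regular zero set of a solution of $Pu_m=0$, then $L$ is real analytic.
\end{proposition}
\begin{proof}
Fix a point of $L$. In a small cylinder $Z$ centered at this point, $L$ and the hypersurfaces $\Phi_m(L)$, for large $m$, are graphs with uniformly small slope. Let $Z'$ be the concentric cylinder of half the size, and take points $x_\pm\in Z'$ on opposite sides of $L$. We normalize $u_m$ so that $\pm u_m(x_\pm)>0$ and $u_m(x_+)-u_m(x_-)=1$.

Let $d_m:=\dist(\cdot,\Phi_m(L))$. Any $x\in Z'\setminus\Phi_m(L)$ can be joined to $x_+$ or $x_-$ by a Harnack chain of $O(1+|\log d_m(x)|)$ balls in $Z\setminus\Phi_m(L)$. Hence $|u_m|\leq Cd_m^{-A}$ in $Z'$, with $C$ and $A$ independent of $m$, and the integrals $\int_{Z'}|u_m|^{1/(2A)}$ are uniformly bounded. The local maximum principle~\cite[Theorem 9.20]{GT98} bounds a solution locally by its $L^r$ quasinorm for any $r>0$. So a subsequence converges locally uniformly in $Z'$ to a solution $u$ with $u(x_+)-u(x_-)=1$.

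This solution is nonnegative on one side of $L$ and nonpositive on the other. Being analytic, it does not vanish identically on either side. By the strong maximum principle and Hopf's lemma, $L\cap Z'$ is the regular zero set of $u$, and is therefore analytic.
\end{proof}

\end{document}
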